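# On the topological type of a real structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify, up to equivariant homeomorphism, the smooth orientation preserving involutions of closed simply connected 4-manifolds whose fixed point set is nonempty and has simply connected complement. The invariants are the fixed point set with its normal Euler numbers, the homology lattice with the classes of the fixed components, and the Viro homomorphism. Apart from some extremal cases, a real algebraic surface of this kind is determined by its intersection form, its real part, and its Pontrjagin–Viro form.

## Introduction

The Pontrjagin–Viro form $\mathcal P$ was introduced by Degtyarev [D] to separate real Enriques surfaces which the classical invariants do not tell apart. For K3 and Enriques surfaces, the completeness of the known invariants comes from the Torelli theorem [N], [DIK]. For other surfaces one may ask whether further topological invariants lie behind $\mathcal P$. We show that there are none when the complement of the real part is simply connected, except for the arithmetic of the homology lattice in extremal cases.

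Call an involution $c$ of a closed simply connected 4-manifold $X$ *simple* if it is smooth, preserves orientation, and has a nonempty fixed point set $F\ne X$ with $\pi_1(X\smallsetminus F)=1$. The results can be stated roughly as follows (see 1.2.1, 1.2.2, and 5.1.1).

*For simple involutions, a diffeomorphism of the fixed point sets and an equivariant isometry of the homology lattices come from an equivariant homeomorphism if and only if they respect the normal Euler numbers, the classes of the components, and the Viro homomorphism. If at most one component is nonorientable, the oriented equivariant homotopy type determines the involution. A simple real algebraic surface which is not extremal is determined by its intersection form, its real part, and the form $\mathcal P$ or the fact that $\mathcal P$ is undefined.*

The first statement is an equivariant version of Freedman's theorem, and it answers Question 13 of [E] for simple involutions. The set $F$ may consist of any number of points and surfaces. No indefiniteness or stabilization is required. This matters for $M$-surfaces, whose homology has no free $\mathbb Z[\mathbb Z/2]$-summand, so that the usual cancellation theorems do not apply.

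Earlier classifications concern special fixed point sets. Free actions and actions with isolated fixed points were treated by Hambleton–Kreck [HK1], [HK2] and Wilczyński (see [E]). Lee–Wilczyński [LW] studied connected orientable surfaces with cyclic knot group. Finashin–Kreck–Viro [FKV] and Conway–Orson–Powell [COP] studied connected nonorientable surfaces in $S^4$, and hence their double branched coverings. For involutions of $S^4$ see [BCC].

The proof uses Kreck's modified surgery [K]. The use of a two-stage Postnikov system and of the torsion in its fourth homology comes from [HK1]. Matching spin structures by Rokhlin–Guillou–Marin forms comes from [FKV], and the passage from local to global isometries is in the spirit of [N] and [LW]. The main new point is that the Viro homomorphism identifies the maps of two exteriors to the Postnikov system along all boundary components at once.

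We do not obtain a smooth or a deformation classification. The hypothesis on $\pi_1$ excludes Enriques surfaces, as well as surfaces whose real part is homologous to zero mod 2. It holds for every simply connected real surface with real points once a point on each real component is blown up (see 5.5).

**Contents.** Section 1 introduces the invariants and states the classification. Section 2 constructs a model $Q$ for the exterior of $F$. Section 3 studies the cohomology and bordism of $Q$, and Section 4 completes the proof. Section 5 deals with real algebraic surfaces.

**Notation.** We put $G=\{1,c\}$ and $\Lambda=\mathbb Z[G]$. For a $G$-module $A$, let $A_\pm=\operatorname{Ker}(1\mp c)$. The elements of $(1+c)A$ are called *norms*. Every $G$-lattice is a direct sum of copies of $\Lambda$ and of the rank one modules $\mathbb Z_+$ and $\mathbb Z_-$.

The Borel construction is $Y_G=Y\times_GS^\infty$, and $H^*_G(Y;A)$ is its cohomology with local coefficients. The generator of $H^1(BG;\mathbb Z/2)$ and all its pull-backs are denoted by $\omega$. Omitted coefficients are integral. Objects attached to a second involution carry a prime.

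## 1. Invariants of an involution

### 1.1. Basic concepts

Let $c$ be a simple involution of an oriented manifold $X$, and let $H=H_2(X)$. The components $F_j$ of $F$ are points and surfaces. Orient the orientable surfaces arbitrarily. Let $U=\bigcup U_j$ be a closed invariant tubular neighborhood of $F$, and put $X^\circ=X\smallsetminus\operatorname{int}U$ and $W=X^\circ/c$. Then $\pi_1(W)=G$.

Let $R_j$ be $\mathbb Z$, $\mathbb Z/2$, or $0$ according as $F_j$ is an orientable surface, a nonorientable surface, or a point. Denote its generator by $e_j$. Intersection with the components is an equivariant homomorphism
$$\rho\colon H\to H_2(X,X^\circ)=R=\textstyle\bigoplus R_j,$$
where $G$ acts trivially on $R$. It is onto, since $H_1(X^\circ)=0$. Its kernel $M$ is the image of $H_2(X^\circ)$.

The manifold $X\smallsetminus\bigcup_{i\ne j}F_i$ is simply connected, and its second homology maps to $M_j=\rho^{-1}(R_j)$. Hence $F_j$ has a class
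$$[F_j]\in M_j\otimes R_j.$$
Unless $F$ has two or more nonorientable components, $M_j\otimes R_j$ embeds in $H\otimes R_j$ and this is the usual fundamental class.

An invariant class $x\in H^2(X;\mathbb Z/2)$ extends to $X_G$, uniquely up to $\omega^2$. Restricting the extension to $F\times BG$ and setting $\omega=1$, we get
$$\operatorname{bv}(x)\in H^*(F;\mathbb Z/2)/\langle1\rangle.$$
This is the cohomological *Viro homomorphism*, cf. [D, 1.1]. It vanishes on norms, since a norm extends as a transfer.

### 1.2. The classification

Let $f\colon F\to F'$ be a diffeomorphism and $\varphi\colon H\to H'$ an equivariant isometry. Number and orient the components of $F'$ by means of $f$. We say that $\varphi$ is *compatible* with $f$ if

1. $f$ preserves the normal Euler numbers of the surface components;
2. $\rho'\varphi=\rho$ and $\varphi[F_j]=[F_j']$ in $M'_j\otimes R_j$ for all $j$;
3. $\operatorname{bv}(\varphi^*x)=f^*\operatorname{bv}(x)$ for all invariant $x\in H^2(X';\mathbb Z/2)$.

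**1.2.1. Theorem.** *Let $(X,c)$ and $(X',c')$ be simple involutions. An orientation preserving equivariant homeomorphism $h\colon X\to X'$ with $h|_F=f$ and $h_*=\varphi$ exists if and only if $\varphi$ is compatible with $f$.*

Necessity is clear, as all the objects involved are topological invariants. Sufficiency is proved in Sections 2–4.

**1.2.2. Corollary.** *Suppose that two simple involutions are related by an equivariant homotopy equivalence of degree one, and that $F$ has at most one nonorientable component. Then they are topologically conjugate.*

*Proof.* On $F$ the equivalence is homotopic to a diffeomorphism $f$. Let $\varphi$ be the induced isometry. Conditions (2) and (3) hold by naturality. Condition (1) follows from (2) for the orientable components. It then follows for the remaining component, since by the $G$-signature theorem the sum of the normal Euler numbers is $\sigma(H_+)-\sigma(H_-)$. ∎

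### 1.3. The universal class

Fix a base point in a component $F_0$. Since $X$ is simply connected and $X_G\to BG$ has a section, there is a unique class $u\in H^2_G(X;H)$ which restricts to $\operatorname{id}\in H^2(X;H)$ and vanishes at the base point.

Let $\tau\in H^2_G(X,X^\circ;R)=\operatorname{Hom}(R,R)$ be the identity. Its components are the equivariant Thom classes of the surfaces $F_j$. On $X$ the classes $\rho_*u$ and $\tau$ agree. Hence
$$\rho_*u=\tau+k\quad\text{in }H^2_G(X;R),\qquad k\in H^2(G;R)=R/2R.$$
At a point of $F_j$ the class $\tau$ restricts to $e_j\bmod 2R$. In particular, $k=e_0\bmod 2R$.

**1.3.1. Lemma.** *One has $\rho(H_+)+R_j=R$ for each $j$, and the map $\rho_*\colon H^1(G;H)\to H^1(G;R)$ is onto.*

*Proof.* The group $\rho(H_+)$ contains $\rho((1+c)H)=2R$. Restricting the relation above to a point of $F_i$ gives $e_i\equiv e_0\bmod\rho(H_+)$ for all $i$. This proves the first statement.

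The group $H^1(G;R)$ is spanned by the $e_j$ with $F_j$ nonorientable. Let $\gamma$ be a one-sided loop in such a component. The normal bundle of $F_j$ is nonorientable along $\gamma$, so the slant product of $\tau|_{\gamma\times BG}$ with $[\gamma]$ is $e_j$. The slant product of $u$ with $[\gamma]$ is the required preimage. ∎

From here to the end of Section 4 we fix a compatible pair $(f,\varphi)$. We identify $F'$ with $F$ and $H'$ with $H$, and we use the same base point.

**1.3.2. Lemma.** *The classes $u$ and $u'$ have the same restriction to $H^2_G(F;H)$.*

*Proof.* Decompose $H$ into indecomposable modules and consider the corresponding components of the difference. By 1.2(2), they all vanish on $F\times\mathrm{pt}$. By 1.2(3), the $\mathbb Z_\pm$-components vanish mod 2. These two tests suffice:

- The group $H^2_G(F;\Lambda)=H^2(F)$ is detected by the first test.
- In $H^2_G(F;\mathbb Z_+)=H^2(F)\oplus H^0(F;\mathbb Z/2)$, the two summands are detected by the first and the second test respectively.
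- The group $H^2_G(F;\mathbb Z_-)=H^1(F;\mathbb Z/2)$ has exponent 2, so its reduction mod 2 is injective. ∎

## 2. A model for the exterior

### 2.1. The space $Q$

Realize Eilenberg–MacLane spaces as topological abelian groups. Then $\rho$ induces a fibration
$$K(H,2)_G\to K(R,2)\times BG$$
with fiber $K(M,2)$. For any map $Y_G\to K(R,2)\times BG$ over $BG$, the vertical homotopy classes of its lifts, if there are any, form a torsor over $H^2_G(Y;M)$.

Fix a map $k\colon BG\to K(R,2)$ representing the class $k$, and let $Q\subset K(H,2)_G$ be the preimage of its graph. Thus $\pi_1(Q)=G$, $\pi_2(Q)=M$, and the higher homotopy groups of $Q$ vanish.

Represent $\tau$ by a map $X_G\to\prod K(R_j,2)$ whose $j$-th component is zero outside the interior of $U_j$. Lift $\tau+k$ to a map $u\colon X_G\to K(H,2)_G$ representing the class $u$. It restricts to
$$g\colon W\simeq X^\circ_G\to Q.$$
This map is an isomorphism on $\pi_1$, and on $\pi_2$ it is the natural epimorphism $H_2(X^\circ)\to M$. So $g$ is 2-connected. The same construction for $X'$ has the same target $Q$.

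### 2.2. Matching near the fixed point set

**2.2.1. Proposition.** *One can choose $u'$ and an orientation preserving disk bundle isomorphism $n\colon U\to U'$ over $f$ so that $u'\circ n=u$ on $U_G$.*

*Proof.* Some $n$ exists by 1.2(1), and it is equivariant because it is linear. The maps $\tau'\circ n$ and $\tau$ are homotopic relative to $\partial U$. On $U_j$ the homotopy can be taken inside the factor $K(R_j,2)$. After lifting this homotopy, $u'\circ n$ and $u$ are lifts of the same map. They differ by a class
$$d\in H^2_G(U;M)=H^2_G(F;M),$$
and we have to make $d$ vanish.

By 1.3.2, $d=\delta b$ for some $b\in H^1_G(F;R)$. The part of $b$ on $F_j$ is an element
$$b_j\in\operatorname{Hom}(H_1(F_j),R)\oplus H^1(G;R).$$
We may change $b$ by the image of $H^1_G(F;H)$. By 1.3.1 we can therefore assume that the second component of $b_j$ is zero.

Forget the action and pass to coefficients in $M_j$. On $X\smallsetminus\bigcup_{i\ne j}\operatorname{int}U_i$ the lift $u$ is a map to $K(M_j,2)$ inducing the natural homomorphism on $H_2$. Hence the image of $d$ in $H^2(F_j;M_j)=M_j\otimes R_j$ is $[F_j']-[F_j]=0$.

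It follows that $b_j\bmod R_j$ lifts to a homomorphism $H_1(F_j)\to H$. It therefore vanishes on the torsion, and by 1.3.1 it lifts to $H_+$. So we can assume that $b_j\in H^1(F_j;R_j)$.

Now compose $n$ with a fiberwise rotation of $U_j$ which makes one full turn across a curve dual to a class $a\in H^1(F_j;R_j)$. This does not change $u'\circ n$ on $F_G$. The homotopy from $\tau'\circ n$ to $\tau$, restricted to $F_G$, changes by a loop of maps to $K(R_j,2)$.

The class of this loop is the $S^1$-component of the equivariant Euler class of the mapping torus of the rotation. (The mapping torus is a disk bundle over $F_j\times S^1$, and the Euler class is taken mod 2 if $F_j$ is nonorientable.) This component is $\pm a$. Lifting the loop changes $d$ by $\pm\delta a$. A suitable rotation of each $U_j$ thus gives $d=0$, and a vertical homotopy of $u'$ finishes the proof. ∎

## 3. Cohomology and bordism of $Q$

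In this section $M$ is any $G$-lattice, and $Q\to BG$ is any fibration with fiber $K(M,2)$ inducing the given action on $M$. Let $\kappa\in H^3(G;M)$ be its Postnikov invariant and $\tilde Q\simeq K(M,2)$ its double covering. The pull-back of a class $x$ to $\tilde Q$ is denoted by $\bar x$.

### 3.1. Cohomology

Let $A^\pm\subset H^2(Q;\mathbb Z/2)$ be the image of $H^2(Q;\mathbb Z_\pm)$.

**3.1.1. Lemma.**

1. *$H^3(Q;\mathbb Z/2)=\omega H^2(Q;\mathbb Z/2)$, and $\omega^3=0$ if $\kappa\neq0$.*
2. *$H^2(Q;\mathbb Z/2)=A^++A^-$.*
3. *A torsion element of $H_4(Q)$ is zero if it is annihilated by all products $xx'$ with $x,x'\in H^2(Q;\mathbb Z/2)$.*

*Proof.* The first part of (1) follows from the Gysin sequence, since $H^3(\tilde Q;\mathbb Z/2)=0$.

Choose a basis of $H^2(\tilde Q)$ consisting of invariant elements $x_i$, anti-invariant elements $y_j$, and pairs $z_l,cz_l$. The class $\kappa$ lives in the $\mathbb Z_-$-summands. We can arrange that it pairs nontrivially with just one basis element $y_0$, which is absent if $\kappa=0$.

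In the Serre spectral sequence mod 2 we then have $d_3y_0=\omega^3$, which completes (1). The $x_i$ extend to $H^2(Q;\mathbb Z_+)$, and the $y_j$ with $j\ne0$ extend to $H^2(Q;\mathbb Z_-)$. The sums $z_l+cz_l$ extend as integral transfers, and $\omega^2$ is integral. This proves (2).

We claim that $H^4(Q;\mathbb Z/2)$ is spanned by products of two classes of degree 2 and by reductions of integral classes. By (1), the kernel of the pull-back to $\tilde Q$ is $\omega^2H^2(Q;\mathbb Z/2)$. The invariant part of $H^4(\tilde Q;\mathbb Z/2)$ is spanned by the following classes:

- norms, which come from integral transfers;
- the classes $z_l\cdot cz_l$ and $y_0^2$, which come from second Chern classes of direct images of line bundles;
- products of two of the $x_i$ and $y_j$, $j\neq 0$;
- the classes $y_0x$ with $x$ in the span of the $x_i$ and $y_j$, $j\ne0$.

For the last type, $d_3(y_0x)=\omega^3x$ is nonzero unless $x=0$. The claim follows.

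An element as in (3) therefore vanishes mod 2. Since $H_4(\tilde Q)$ is torsion free, the transfer shows that the torsion of $H_4(Q)$ has exponent 2. So the element is zero. ∎

### 3.2. Bordism

Let $w\in H^2(Q;\mathbb Z/2)$. Denote by $B(w)\to BSO$ the homotopy pull-back of $w\colon Q\to K(\mathbb Z/2,2)$ along $w_2$. A map $g\colon V\to Q$ of an oriented manifold lifts to a $B(w)$-structure if and only if $g^*w=w_2(V)$.

**3.2.1. Proposition.** *Assume that $\bar w$ is a norm. Then a closed 4-dimensional $B(w)$-manifold $V$ bounds whenever $\sigma(V)=0$ and $g_*[V]=0$ in $H_4(Q)$.*

*Proof.* We use the James spectral sequence [T, §3.1]:
$$E^2_{p,q}=H_p(Q;\Omega_q^{\mathrm{Spin}})\Rightarrow\Omega_{p+q}(B(w)).$$
The differential $d^2$ from the row $q=1$ is dual to $\operatorname{Sq}^2_w=\operatorname{Sq}^2+w$. From the row $q=0$ it is the same map preceded by reduction mod 2. The class of $V$ has filtration at most 3. The term $E_{1,3}$ vanishes, and filtration 0 is generated by the K3 surface.

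By assumption, $w$ is the sum of a transfer and $\varepsilon\omega^2$ for some $\varepsilon\in\mathbb Z/2$. Hence $\omega w=\varepsilon\omega^3$.

*The term $E_{3,1}$.* The dual of $E^3_{3,1}$ consists of the classes $\omega x$ such that
$$\operatorname{Sq}^2_w(\omega x)=\omega x^2+\omega^2\operatorname{Sq}^1x+\varepsilon\omega^3x$$
annihilates $H_5(Q)$, taken modulo $\omega w$. A class annihilating $H_5(Q)$ is the reduction of an integral class, so $\operatorname{Sq}^1$ kills it. Thus
$$\omega^2x^2+\varepsilon(\omega^4x+\omega^3\operatorname{Sq}^1x)=0.$$
No differential hits the term $E^{2,4}$ of the Serre spectral sequence, so $\bar x^2$ must be a norm. In the basis of 3.1.1 one sees that $\bar x$ is then a norm too. Hence $\omega x$ is $0$ or $\omega^3$.

If $\omega x=\omega^3\neq0$, then $\kappa=0$ and so $\omega^6\ne0$. The relation with $x=\omega^2$ gives $\varepsilon=1$, that is, $\omega x=\omega w$. Thus $E^3_{3,1}=0$.

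*The term $E_{2,2}$.* The dual of $E^3_{2,2}$ consists of the classes $x$ with $x^2=wx$. Since $H^*(\tilde Q;\mathbb Z/2)$ is a domain, $\bar x$ is $0$ or $\bar w$. So this dual lies in the span of $w$ and $\omega^2$.

Suppose first that $w=\omega^2$. For $Q=BG$ the terms $E_{4,0}$ and $E^\infty_{3,1}$ vanish, and $E^2_{2,2}=\mathbb Z/2$. An Enriques surface has $w_2=\omega^2$ and signature $-8$. So this $\mathbb Z/2$ survives, and the signature is injective on the bordism group. For general $Q$, the projection $Q\to BG$ is injective on $E^3_{2,2}$, hence on $E^\infty_{2,2}$. Thus $V$ has filtration 0 and bounds.

Suppose now that $w\ne\omega^2$. There is a map $j\colon\mathbb{RP}^2\to Q$ with $j^*\omega\ne0$ and $j^*w=0$: either $w=0$, or $\bar w\ne0$ and we can correct $j$ by a sphere. We show that $j_*[\mathbb{RP}^2]$ dies in $E^\infty_{2,2}$.

The action of $S^3$ on $\mathbb{RP}^2$ by rotations gives a map $m\colon S^3\times\mathbb{RP}^1\to\mathbb{RP}^2$. Give the source any spin structure. A regular fiber of $m$ is also a regular fiber of the covering map $S^3\times S^1\to S^2$. The latter is homotopic to the projection to $S^3$ followed by the Hopf map. The spin structure induced on the double covering $S^1$ is the nonbounding one. So the fiber has Arf invariant 1, and $j\circ m$ represents $j_*[\mathbb{RP}^2]$ in $E_{2,2}$.

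On the other hand, $\pi_3(Q)=\pi_4(Q)=0$. Hence $j\circ m$ extends over $D^4\times\mathbb{RP}^1$, and so does the $B(w)$-structure. This proves the assertion.

Consequently, $E^\infty_{2,2}$ vanishes if $w=0$ and has order at most 2 if $\bar w\ne0$. In the latter case, compose the fibration of a rational elliptic surface with a sphere in $Q$ on which $w\neq0$. This gives an element of filtration 2 and signature $-8$. In both cases the signature is injective on filtration 2. ∎

## 4. Proof of Theorem 1.2.1

Choose $n$, $u$, and $u'$ as in 2.2.1. Put $V=W\cup_n(-W')$ and $\tilde V=X^\circ\cup_n(-X'^\circ)$. The maps of 2.1 fit together to give $g\colon V\to Q$. By additivity, $2\sigma(V)=\sigma(\tilde V)=\sigma(X)-\sigma(X')=0$. Clearly $\chi(W)=\chi(W')$.

### 4.1. The fundamental class

**4.1.1. Lemma.** *One can change the lift $u$ in the interior of $X^\circ$, without changing the homomorphism it induces on $H_2(X)$, so that $g_*[V]=0$.*

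*Proof.* The image of $[\tilde V]$ in $H_4(K(H,2))$ is $u_*[X]-u'_*[X']$. This vanishes because $\varphi$ is an isometry. The map $H_4(K(M,2))\to H_4(K(H,2))$ is injective, so $g_*[V]$ has zero transfer and is a torsion element. By 3.1.1(3), it suffices to kill the form
$$\beta(x,x')=\langle xx',g_*[V]\rangle\quad\text{on }H^2(Q;\mathbb Z/2).$$

Products of two elements of $A^+$, or of two elements of $A^-$, are reductions of integral classes. So $\beta$ vanishes on $A^+$ and on $A^-$. By 3.1.1(2), $\beta$ is a sum of forms $s\otimes b+b\otimes s$, where $s,b\in H_2(Q;\mathbb Z/2)$ annihilate $A^-$ and $A^+$ respectively.

By the universal coefficient theorem, $s$ and $b$ are reductions of torsion elements of $H_2(Q;\mathbb Z_-)$ and $H_2(Q)$. The group $H_2(Q)$ is a quotient of $M$, and the transfer shows that its torsion comes from $M_-$. So we may regard $b$ as an element of $M_-$, that is, as a homomorphism $\mathbb Z_-\to M$.

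Since $g|_W$ is 2-connected, the torsion element representing $s$ lifts to $\hat s\in H_2(W;\mathbb Z_-)$. The transfer of $\hat s$ maps to zero in $M$, and so it vanishes in $H_2(X)$. In particular, $\hat s\cdot\hat s=0$.

Let $D\hat s\in H^2(W,\partial W;\mathbb Z_-)$ be the Poincaré dual class, and change the lift by $b_*D\hat s\in H^2(W,\partial W;M)$. The homomorphism $u_*\colon H_2(X)\to H$ is unchanged, so $g_*[V]$ remains a torsion element. The class $g^*x$ changes by $\langle x,b\rangle D\hat s$. Therefore $\beta$ changes by
$$s\otimes b+b\otimes s+(\hat s\cdot\hat s)\,b\otimes b=s\otimes b+b\otimes s.$$
Repeating this, we obtain $\beta=0$. ∎

### 4.2. The normal structure

**4.2.1. Lemma.** *There is a class $w\in H^2(Q;\mathbb Z/2)$ such that $g^*w=w_2(V)$ and $\bar w$ is a norm.*

*Proof.* The map $H_2(W;\mathbb Z/2)\to H_2(Q;\mathbb Z/2)$ is onto. By the relative Hurewicz theorem, its kernel is spanned by the image of
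$$\operatorname{Ker}[H_2(X^\circ)\to H_2(X)]=\partial H_3(U,\partial U).$$
The projection $U\to U/c$ has degree 2 on the normal disks, so this image vanishes mod 2. Hence $H^2(Q;\mathbb Z/2)$ maps isomorphically onto $H^2(W;\mathbb Z/2)$. The same holds for $W'$.

Let $w$ correspond to $w_2(W)$. Then $w_2(V)+g^*w$ comes from a class $t\in H^2(W',\partial W';\mathbb Z/2)$. For every $x\in H^2(Q;\mathbb Z/2)$, the Wu formula gives
$$\langle t\cdot g^*x,[W']\rangle=\langle x^2+wx,g_*[V]\rangle=0.$$
By Poincaré duality on $W'$, we get $t=0$.

Finally, let $m\in M$ be invariant mod $2M$. By Arnol'd's lemma [D, 3.2.3], $m\cdot cm$ is congruent mod 2 to the intersection of $m$ with the two-dimensional part of $F$. So $\bar w(m)\equiv m\cdot m\equiv m\cdot cm\equiv0$. Thus $\bar w$ annihilates the invariants of $M/2M$, which means that it is a norm. ∎

### 4.3. Surgery

Give $V$ a $B$-structure, where $B=B(w)$. Since $B\mathrm{Spin}$ is 3-connected, the maps $W\to B$ and $W'\to B$ are 2-connected. By 3.2.1, $V$ bounds a $B$-manifold $Z$.

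In this situation Kreck defines an obstruction $\theta(Z)\in l_5(\Lambda)$. It is represented by a half rank direct summand $S$ of a hyperbolic quadratic $\Lambda$-module. We need two of its properties.

- If $\theta(Z)$ is elementary, then $Z$ is $B$-bordant relative to the boundary to an $s$-cobordism [K, Theorems B and 4].
- There is an epimorphism $S\to\operatorname{Ker}[\pi_2(W)\to\pi_2(B)]$ preserving the forms [K, Proposition 8].

Here this kernel is $\operatorname{Ker}[H_2(X^\circ)\to H_2(X)]$, on which the equivariant intersection form $\lambda$ vanishes. The quadratic refinement $\mu$ vanishes as well, since $2\mu(x)=\lambda(x,x)$ in the torsion free group $\Lambda$. So $S$ is a Lagrangian.

As $\operatorname{Wh}(G)=0$, the obstruction lies in the Wall group $L_5(\Lambda)$, which is zero [W, Theorem 13A.1]. Thus $\theta(Z)$ is elementary, and we can assume that $Z$ is an $s$-cobordism.

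By [FQ, Theorem 7.1A], $Z$ is topologically a product. Pass to the double covering and glue in $U\times[0,1]$. We obtain an equivariant homeomorphism $h\colon X\to X'$ extending $n$, together with a homotopy $u'\circ h\simeq u$ of maps to $K(H,2)$. Hence $h|_F=f$ and $h_*=\varphi$. ∎

## 5. Real algebraic surfaces

### 5.1. The statement

Let $X$ be a simply connected nonsingular projective surface with a simple real structure $c$ and real part $F$. The normal Euler number of $F_j$ is $-\chi(F_j)$, so condition 1.2(1) is automatic. The lattice $H_+$ is even, since it is orthogonal to the canonical class. The form $\mathcal P$ is defined if and only if $F$ is a characteristic surface in $X$ [D, 3.2.2].

Let $L\subset H_+$ be the orthogonal complement of the orientable components, and let $\bar L$ be its quotient by the radical. Call $X$ *ordinary* if

1. $H_-$ and $\bar L$ are indefinite of rank at least 3, and
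2. $\operatorname{rk}L\ge\nu+2$, where $\nu$ is the number of orientable components other than spheres.

These conditions are numerical. Write $\chi=\chi(F)$. The lattices $H_-$ and $H_+$ have inertia indices
$$\bigl(p_g+1,\tfrac12(h^{1,1}-\chi)\bigr)\quad\text{and}\quad\bigl(p_g,\tfrac12(h^{1,1}+\chi-2)\bigr).$$
The indices of $\bar L$ are obtained from those of $H_+$ by subtracting the numbers of orientable components with $\chi(F_j)\le0$ and with $\chi(F_j)\ge0$, respectively. So indefiniteness means that the corresponding inequalities of Comessatti and Arnol'd are strict. For an $(M-a)$-surface with $s$ spheres and $t$ nonorientable components, condition (2) reads $a+s+2t\ge4$.

**5.1.1. Theorem.** *Let $X$ and $X'$ be simply connected projective surfaces with simple real structures and isomorphic intersection forms, and let $X$ be ordinary. There is an orientation preserving equivariant homeomorphism $X\to X'$ if and only if there is a diffeomorphism $f\colon F\to F'$ for which one of the following holds:*

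1. *the Pontrjagin–Viro form is defined for neither surface;*
2. *it is defined for both, and $\mathcal P'\circ f_*=\mathcal P$.*

*If $X$ is not spin, every such $f$ extends to an equivariant homeomorphism.*

Necessity is clear. By 1.2.1, it remains to find an isometry compatible with $f$. We construct it first stably, then locally, and then over $\mathbb Z$.

### 5.2. Stable equivalence

**5.2.1. Lemma.** *The map $f$ extends to an equivariant diffeomorphism after both $X$ and $X'$ are summed with several conjugate pairs of copies of $S^2\times S^2$. If $X$ is spin, one may first have to compose $f$ with reflections of some components.*

*Proof.* Choose a bundle isomorphism $n$ over $f$ and form $V=W\cup_n(-W')$. As before, $\sigma(V)=0$ and $\chi(W)=\chi(W')$. By [K, Theorem 2], $n$ extends to a stable diffeomorphism of $W$ and $W'$ if $V$ bounds as a $B$-manifold for a structure which is 2-connected on $W$ and on $W'$.

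The manifold $X^\circ$ is spin if and only if some union $F^1$ of components is characteristic in $X$. In that case $F\smallsetminus F^1$ is orthogonal to $H_+$ mod 2, by Arnol'd's lemma. By 1.3.1, $F^1$ is then empty or equal to $F$. So there are three cases, and $X$ and $X'$ belong to the same one.

*Case 1: $X^\circ$ is not spin.* Take $B=BG\times BSO$. Its fourth bordism group is detected by the signature.

*Case 2: $F$ is characteristic.* Then $W$ is spin [D, 3.1.2]. Choose a spin structure $\mathfrak s$ on $W$, and let $F^1$ be the union of the components across which it does not extend. The structure $\mathfrak s+\omega$ corresponds in the same way to $F^2=F\smallsetminus F^1$. Both $F^1$ and $F^2$ are characteristic in $X/c$.

By [D, 4.1.5 and 4.2.1], $\mathcal P$ determines which unions of components are characteristic in $X/c$, and it determines their Rokhlin–Guillou–Marin forms. Hence $f(F^1)$ corresponds to a spin structure $\mathfrak s'$ on $W'$, and $f$ preserves the forms on $F^1$ and $F^2$.

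A spin structure on a normal circle bundle which is nonbounding on the fibers is determined by its quadratic form [KT]. Applying this to $\mathfrak s$ over $F^1$ and to $\mathfrak s+\omega$ over $F^2$, we see that $n$ matches $\mathfrak s$ and $\mathfrak s'$. So $V$ is spin, and 3.2.1 applies with $Q=BG$ and $w=0$.

*Case 3: $X$ is spin.* Lift $c$ to the spin bundle. At a fixed point the lift acts as the Clifford product of an orthonormal basis of the normal plane. So it has order 4 and orients $F$. Do the same for $X'$, and adjust $f$ so that it preserves these orientations.

A rotation of class $a$, as in 2.2.1, changes the spin structure of $U$ by $a\bmod2$. So we can choose $n$ to preserve the spin structures, and it then intertwines the two lifts. Thus $\tilde V$ is spin and its deck translation has a lift whose square is $-1$. This means that $w_2(V)=\omega^2$, and 3.2.1 applies with $Q=BG$ and $w=\omega^2$. ∎

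### 5.3. Local cancellation

Conditions 1.2(2) and 1.2(3) make sense for isometries over the ring $\mathbb Z_p$ of $p$-adic integers. For odd $p$, and also over $\mathbb Q$, they only say that the classes of the orientable components are preserved.

**5.3.1. Lemma.** *Compatible isometries $H\to H'$ exist over $\mathbb Q$ and over every $\mathbb Z_p$.*

*Proof.* Consider the symmetric $\Lambda$-bilinear form $\lambda(x,y)=x\cdot y+(x\cdot cy)c$. By 5.2.1, a compatible isometry exists after hyperbolic $\Lambda$-planes are added. We cancel these planes one at a time.

Let $(v,v^*)$ and $(r,r^*)$ be two hyperbolic pairs in the stabilized module $M$. It suffices to move the plane of the second pair to that of the first by an automorphism compatible with $\operatorname{id}_F$.

For $a$ in the span of the four vectors with $\lambda(a,v)=0$, define the transvection
$$T(v,a)x=x+\lambda(x,v)a-\lambda(x,a)v-\tfrac12\lambda(a,a)\lambda(x,v)v.$$
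It satisfies 1.2(2) because $v,a\in M$. It satisfies 1.2(3) because it changes each invariant cohomology class by a norm. The interchange of $v$ and $v^*$ is compatible as well.

The ring $\mathbb Z_2[G]$ is local. The other coefficient rings are products of two local rings, which we treat separately. Write $r=\alpha v+\beta v^*+z$ with $z$ orthogonal to $v$ and $v^*$. Let $z^*$ be the analogous component of $r^*$.

One of $\alpha$, $\beta$, and $\lambda(z,z^*)$ is a unit. After the interchange or $T(v^*,z^*)$, we may assume that $\beta$ is a unit. Then $T(v,-z/\beta)$ takes $r$ to an isotropic vector $\alpha'v+\beta v^*$, which must be $\beta v^*$. A further transvection $T(v^*,a)$ takes $r^*$ to $\beta^{-1}v$. ∎

### 5.4. Proof of Theorem 5.1.1

The compatible automorphisms of $H\otimes\mathbb Q$ form an algebraic group $\Gamma=\Gamma_+\times\Gamma_-$. Here $\Gamma_-=O(H_-)$, and $\Gamma_+$ is a split extension of $O(\bar L)$ by a unipotent group. Each factor therefore has a determinant and a spinor norm. Let $K_p\subset\Gamma(\mathbb Q_p)$ be the open subgroup of compatible automorphisms of $H\otimes\mathbb Z_p$.

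**5.4.1. Lemma.** *For odd $p$, the group $K_p\cap\Gamma_\pm$ contains reflections with any unit spinor norm. The group $K_2\cap\Gamma_\pm$ contains a rotation with spinor norm 5.*

*Proof.* It suffices to find, in each of $H_-\otimes\mathbb Z_p$ and $L\otimes\mathbb Z_p$, a sublattice $T$ of rank 2 which is unimodular or, if $p=2$, is 2-modular and contained in $M\otimes\mathbb Z_2$.

Indeed, for odd $p$ such a lattice represents all units. For $p=2$, rescale $T$ to a unimodular lattice.

- If it is odd, with orthogonal basis $v,b$, take the reflections in $v$ and $v+2b$.
- If it is even, choose $v$ and $b$ with $v^2\equiv2\bmod4$ and $v\cdot b$ odd, and take the reflections in $v$ and $v+4b$.

The product of the two reflections has spinor norm 5 and is the identity mod $4T$. Extend it by the identity on $T^\perp$. It then moves each element of $H\otimes\mathbb Z_2$ by an element of $4T^*\subset2M\otimes\mathbb Z_2$, where $T^*$ is the dual lattice for the original form. It also fixes the classes of the orientable components. So it lies in $K_2$.

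Consider $H_-$. We have $2H_-^*=(1-c)H\subset M\cap H_-$. So $H_-$ is unimodular at odd primes. At 2 it is the sum of a unimodular lattice and a 2-modular lattice contained in $M\otimes\mathbb Z_2$. Since $\operatorname{rk}H_-\ge3$, the required $T$ exists.

Now let $D$ be the cokernel of $L\to\operatorname{Hom}(L,\mathbb Z)$. It is a quotient of $H$. For each orientable component choose $m_j\in H$ with $\rho(m_j)=e_j$. The elements $m_j+cm_j$ generate $2D$. If $F_j$ is a sphere, then $m_j+cm_j+[F_j]\in L$, and this generator vanishes. So $2D$ has at most $\nu$ generators.

By 5.1(2), for odd $p$ the unimodular part of $L\otimes\mathbb Z_p$ has rank at least 2. For $p=2$ the same holds for the unimodular and 2-modular parts together. As $L$ is even, we are done unless all products in $L$ are even. In that case we need to show that $L\subset M$.

Let $F_j$ be nonorientable. The functional $x\mapsto x\cdot F_j$ on $H_+$ vanishes on $(1+c)H=2H_+^*$. Hence it equals $x\mapsto x\cdot y\bmod2$ for some $y\in H_+$. The products of $y$ with the orientable components are even, so after subtracting a norm we have $y\in L$. Thus the functional vanishes on $L$. ∎

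Identify $H'\otimes\mathbb Q$ with $H\otimes\mathbb Q$ by 5.3.1. The local isometries, taken to be the identity for almost all $p$, form a finite adele $\gamma$ of $\Gamma$. We need to show that $\gamma\in\Gamma(\mathbb Q)\prod K_p$, and we argue in each factor separately.

The rotations of an indefinite rational space of dimension at least 3 realize all spinor norms [OM, 101:8]. So we can multiply $\gamma$ by a rational element to achieve the following: the determinant at 2 is 1, the spinor norm is a unit at every $p$, and the spinor norm at 2 is congruent to $1\bmod4$.

By 5.4.1, multiplication by an element of $\prod K_p$ then makes all determinants and spinor norms trivial. Strong approximation holds for the spinor kernel [OM, 104:4] and for unipotent groups. Hence $\gamma\in\Gamma(\mathbb Q)\prod K_p$.

The resulting rational isometry is integral and compatible at every prime. By Theorem 1.2.1, it is induced by an equivariant homeomorphism extending $f$. ∎

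### 5.5. Examples

If $X$ is simply connected, $\pi_1(X\smallsetminus F)$ is normally generated by the meridians of the components. Blowing up a real point is an equivariant connected sum with $\overline{\mathbb{CP}}{}^2$. In this summand a nonreal line meets the real part transversally at a single point, which kills the meridian. So a real structure with real points becomes simple once a point on each component is blown up. Then $L=H_+$, and the surface is ordinary whenever $H_+$ and $H_-$ are indefinite of rank at least 3.

The form $\mathcal P$ cannot be omitted from 5.1.1. Take an $M$-K3 surface whose real part consists of a surface of genus 2 and nine spheres [N]. Blow up one point on each of eight spheres. Then blow up either

- one point on the genus 2 component and six on the last sphere, or
- two points on the genus 2 component and five on the last sphere.

The two surfaces are ordinary and have isomorphic lattices with involution. Both have real part $V_5\sqcup V_6\sqcup8V_1$, where $V_q=\#_q\mathbb{RP}^2$.

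On the first homology of the genus 2 component, the Brown invariant of $\mathcal P$ is the signature of the even unimodular lattice $H_-$ of the K3 surface, which is $0\bmod8$. Each blow-up adds $-1$. So the Brown invariant on $H_1(V_5;\mathbb Z/2)$ is $-1$ in the first case and $-5$ in the second, and the two real structures are topologically distinct.
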